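\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Euc}{\operatorname{E}}
\newcommand{\Orth}{\operatorname{O}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\HS}{\mathrm{HS}}

\title{Sharp bounds on the Euclidean distortion\\ of an orbit space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every nontrivial closed group $G$ of isometries of $\R^d$, we embed the orbit space $\R^d/G$ into a Hilbert space with distortion $O(\sqrt{\min\{d,\log|G|\}})$. This is optimal in both parameters. In particular, the Euclidean contortion of a finite group is $O(\sqrt{\log|G|})$, and every flat torus or flat orbifold of dimension $d$ has Euclidean distortion $O(\sqrt d)$.
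\end{abstract}

\tableofcontents

\section{Introduction}

In this paper, we determine up to a constant factor how far a quotient of Euclidean space can be from a subset of Hilbert space, in terms of the dimension and the size of the group. We describe the problem in Section~\ref{sec.motivation}, survey earlier bounds in Section~\ref{sec.related}, and state our results in Section~\ref{sec.results}.

\subsection{Motivation}\label{sec.motivation}

Point clouds, graphs and periodic signals are stored as vectors only after an arbitrary choice, such as a labeling or an origin. Forgetting that choice amounts to passing to the orbits $[x]=Gx$ of a closed subgroup $G$ of the Euclidean group $\Euc(d)$. These orbits form a metric space $\R^d/G$ under
\[
d_G([x],[y]):=\min_{g\in G}|x-gy|.
\]
A bilipschitz map from this space to a Hilbert space lets one run Euclidean algorithms on orbits, at a cost governed by its distortion~\cite{CIM}.

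\begin{definition}
The \textbf{Euclidean distortion} $c_2(X)$ of a metric space $X$ is the infimum of all $D$ for which some map $f$ into a Hilbert space satisfies
\[
d_X(x,y)\le\|f(x)-f(y)\|\le D\cdot d_X(x,y)\qquad\forall x,y\in X.
\]
The \textbf{Euclidean contortion} $\Upsilon(G)$ of a finite group $G$ is the supremum of $c_2(V/G)$ over its finite-dimensional orthogonal representations $V$.
\end{definition}

Contortion was introduced by Blum-Smith, Derksen, Mixon, Qaddura and Vose~\cite{BDMQV}. They proved that it controls the distortion of any quotient of a metric space by $G$, and they asked for the infimum of the exponents $\alpha$ for which $\Upsilon(G)=O(|G|^\alpha)$. The companion problem is to bound $c_2(\R^d/G)$ in terms of $d$ alone. We settle both.

\subsection{Related work}\label{sec.related}

\subsubsection{Finite groups}

The best general bound we know of is $\Upsilon(G)=O(|G|^{5/2}\sqrt{\log|G|})$, obtained by Mixon and Qaddura~\cite{MQ} from random max filters. In~\cite{BDMQV}, the contortion is computed for $|G|\le3$, bounded by $\sqrt{|G|}$ for $|G|=2^a3^b$, and shown to be unbounded. Anderson~\cite{Anderson} compares the distortions of different diagonal powers of one representation. For clouds of $n$ points modulo relabeling, sorting gives distortion $O(n^2)$~\cite{DWTFB}.

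\subsubsection{Flat tori}

Khot and Naor~\cite{KN} found $d$-dimensional flat tori of distortion $\Omega(\sqrt d)$. Haviv and Regev~\cite{HR} proved the upper bound $O(d\sqrt{\log d})$, and Agarwal, Regev and Tang~\cite{ART} improved it to $O(\sqrt{d\log d})$. Das and Rosendal~\cite{DR} used the lower bound to show that the shift quotient $\ell^2(\mathbb Z)/\mathbb Z$ has infinite distortion.

\subsubsection{General groups of isometries}

Eriksson-Bique~\cite{EB} embedded all complete flat orbifolds of dimension $d$ with distortion $e^{O(d^4\log d)}$, into a space whose dimension depends only on $d$. He suggested that the true growth of the distortion is polynomial. For arbitrary closed groups, finiteness of the distortion follows from work of Zolotov~\cite{Zolotov}; see also~\cite[Section~1.2.1 and Appendix~B]{BDMQV}.

\subsubsection{Methods}

Representing a point of a quotient by a periodized Gaussian goes back to~\cite{HR,ART}. Weighting each scale by the local growth that it contributes is the idea behind measured descent~\cite{KLMN}. The reversed Brownian motion below is a reparametrization of Eldan's stochastic localization~\cite{Eldan}, and the drift we subtract from it is a multiple of the heat-flow transport field used by Kim and Milman~\cite{KM}. Lemma~\ref{lem.threshold} is in the spirit of the strengthened Fisher information inequalities of Johnson and Barron~\cite{JB}. Our lower bounds use the Fourier method of~\cite{KN}.

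\subsection{Summary of results}\label{sec.results}

We write $A\lesssim B$ if $A\le CB$ for a universal constant $C$, and $A\asymp B$ if also $B\lesssim A$.

\subsubsection{General results}

Section~\ref{sec.tools} proves our main theorem.

\begin{theorem}\label{thm.main}
For every nontrivial closed subgroup $G\le\Euc(d)$,
\[
c_2(\R^d/G)\lesssim\sqrt k,\qquad\text{where}\quad k:=\min\{d,\log_2|G|\}.
\]
\end{theorem}

Here $k=d$ if $G$ is infinite. The proof observes an orbit through Gaussian noise. As the noise grows, each direction passes abruptly from visible to hidden (Section~\ref{sec.smoothing}). One embedding separates pairs of orbits that differ in a visible direction (Section~\ref{sec.visible}). A second, which is the main new construction, separates the remaining pairs (Section~\ref{sec.hidden}). It sends an orbit to the law of a random path, and its Lipschitz constant is universal.

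\subsubsection{Applications}

In Section~\ref{sec.applications}, we show that Theorem~\ref{thm.main} is sharp for every dimension and every bound on the order of the group. We also show that
\[
\sqrt{\frac{\log|G|}{\log\log|G|}}\lesssim\Upsilon(G)\lesssim\sqrt{\log|G|}
\]
for every finite group of order at least $16$, and that the upper bound is the true order for every nontrivial abelian group. Thus the exponent sought in~\cite{BDMQV} is $\alpha=0$. Table~\ref{table} compares our bounds with earlier ones.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|lll|}
\hline
space & previous bound & new bound\\
\hline\hline
$V/G$, $G$ finite & $O(|G|^{5/2}\sqrt{\log|G|})$ \cite{MQ} & $O(\sqrt{\log|G|})$, sharp\\
flat $d$-torus & $O(\sqrt{d\log d})$ \cite{ART} & $O(\sqrt d)$, sharp\\
flat $d$-orbifold & $e^{O(d^4\log d)}$ \cite{EB} & $O(\sqrt d)$, sharp\\
$\R^d/G$, $G$ closed & finite \cite{Zolotov} & $O(\sqrt d)$, sharp\\
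$n$ points in $\R^m$ & $O(n^2)$ \cite{DWTFB} & $O(\sqrt{n\min\{m,\log n\}})$\\
\hline
\end{tabular}
\caption{Upper bounds on Euclidean distortion. Sharpness refers to the worst case in each class.\label{table}}
\end{table}

\section{Toolbox for the upper bound}\label{sec.tools}

Throughout this part, $V=\R^d$, and $G$ and $k$ are as in Theorem~\ref{thm.main}. The linear part of $g\in G$ is $\bar g$. Haar measure $dg$ on $G$ is bi-invariant by Lemma~\ref{lem.regularity} in Appendix~\ref{app.regularity}. That appendix also justifies our differentiations under the integral sign and integrations by parts, and shows that the stochastic integrals under the measure $\Pp_x$ below are true martingales away from $t=0$.

\subsection{Gaussian smoothing of an orbit}\label{sec.smoothing}

Let $\gamma_t$ be the density of $N(0,tI)$, and put
\[
p_t(x,z):=\int_G\gamma_t(z-gx)\,dg,\qquad f_t(z):=\log p_t(x,z).
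\]
The function $p_t$ is $G$-invariant in each variable. We always use $\nabla$ for derivatives in $z$, and $\partial_v$ for the derivative in $x$ in the direction $v$. To handle noncompact groups, put
\[
\rho(z):=\frac{\gamma_1(z)}{\int_G\gamma_1(gz)\,dg},\qquad d\nu:=\rho\,dz,
\]
so that $\int_G\rho(gz)\,dg=1$ for every $z$.

Let $W$ be a standard Brownian motion in $V$. Set $X:=gx$ and $Y_t:=X+W_t$ for $0\le t\le1$. Let $\Pp_x$ be the law of $(g,Y)$ when the product of $dg$ and the law of $W$ is weighted by $\rho(Y_1)$. If $\Psi(hg,hY)=\Psi(g,Y)$ for all $h\in G$, then substituting $\bar gW$ for $W$ gives
\begin{equation}\label{eq.transfer}
\E_x\Psi(g,Y)=\E\,\Psi(\mathrm{id},x+W).
\end{equation}
In particular, $\Pp_x$ is a probability measure, and we drop the subscript from $\E_x$ when $x$ is fixed. The same substitution gives $\int\phi\,p_t(x,\cdot)\,d\nu=\E\phi(x+W_t)$ for invariant $\phi$ and all $t>0$.

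We run time backwards. Put $\tau:=1-t$ and $\F_t:=\sigma(Y_s:t\le s\le1)$. The weight $\rho(Y_1)$ is $\F_1$-measurable, so it does not affect conditional laws. Given $\F_t$, the law of $g$ is $\gamma_t(z-gx)\,dg/p_t(x,z)$ with $z=Y_t$, and we denote expectation under this law by $\E^{t,z}$. For $t<s$, the density of $Y_t$ given $\F_s$ is
\begin{equation}\label{eq.kernel}
z\mapsto\frac{p_t(x,z)\,\gamma_{s-t}(Y_s-z)}{p_s(x,Y_s)}.
\end{equation}
This is a Doob transform of Brownian motion. Hence there is a Brownian motion $B$ in the time $\tau$ such that
\begin{equation}\label{eq.sde}
dY=\nabla f_t(Y)\,d\tau+dB,\qquad Y_1\sim p_1(x,\cdot)\,\nu.
\end{equation}

Given $v\in V$, put $u:=\bar gv$, and define functions of $z$ by
\begin{gather*}
\hat x_t:=\E^{t,z}X=z+t\nabla f_t,\qquad \hat u_t:=\E^{t,z}u,\qquad H_t:=\nabla^2f_t,\\
S_t=S_t^v:=\partial_vf_t=\tfrac1t\,\E^{t,z}\ip{u}{z-X}.
\end{gather*}
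Inside expectations, these are evaluated at $Y_t$. The function $S_t$ is invariant, and~\eqref{eq.transfer} shows that
\begin{equation}\label{eq.score}
S_t^v(x+W_t)=\E\big[\ip{v}{W_t}/t\ \big|\ [x+W_t]\big].
\end{equation}
We record two identities. The first is Gaussian integration by parts, applied after~\eqref{eq.transfer} and combined with~\eqref{eq.score}. The second is the It\^o isometry for the martingale $\hat u_t(Y_t)=\E[u|\F_t]$. For $0<s<t\le1$,
\begin{gather}
\E\ip{\hat u_t}{\nabla S_t}=\E\ip{u}{\nabla S_t}=\E S_t^2,\label{eq.ibp}\\
\int_s^t\E\|\nabla\hat u_\sigma\|_\HS^2\,d\sigma=\E|\hat u_s|^2-\E|\hat u_t|^2\le|v|^2.\label{eq.isometry}
\end{gather}

\begin{definition}
The \textbf{visibility matrix} $M_t(x)$ and the \textbf{estimation error} $m_t(x)$ are given by
\[
\ip{v}{M_t(x)w}:=t\,\E\big[(S_t^vS_t^w)(x+W_t)\big],\qquad m_t(x):=\E|x-\hat x_t(x+W_t)|^2.
\]
\end{definition}

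Thus $M_t/t$ is the Fisher information about $x$ in the orbit $[x+W_t]$, and $m_t$ is the mean conditional variance of $X$. We have $M_t(gx)=\bar gM_t(x)\bar g^{-1}$, and $0\preceq M_t\preceq I$ by~\eqref{eq.score}. The first lemma says that $M_t$ decreases, and that it cannot linger far from an orthogonal projection.

\begin{lemma}\label{lem.threshold}
For $0<s<t$, the following hold at every $x$:
\begin{itemize}
\item[(a)] $M_t\preceq M_s^2+\frac st(M_s-M_s^2)\preceq M_s$;
\item[(b)] $(I-M_s)M_t(I-M_s)\preceq\frac stM_s$.
\end{itemize}
\end{lemma}

\begin{proof}
Convolution with $\gamma_{t-s}$ preserves invariant functions, and $\E[W_s/s\,|\,W_t]=W_t/t$. Testing~\eqref{eq.score} against invariant functions therefore gives
\[
S_t^v(x+W_t)=\E\big[S_s^v(x+W_s)\ \big|\ [x+W_t]\big].
\]
By~\eqref{eq.score}, $S_s^v(x+W_s)$ has mean zero, and its covariance with $\ip{w}{W_s}$ is $\ip{M_sv}{w}$. So its Hermite expansion in $W_s$ has the form
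\[
S_s^v(x+W_s)=\ip{M_sv}{W_s}/s+R,\qquad \E R^2=\ip{v}{(M_s-M_s^2)v}/s,
\]
where $R$ contains only degrees at least two. Conditioning on $W_t$ preserves Hermite degree and multiplies the squared norm in degree $n$ by $(s/t)^n$. Conditioning further on $[x+W_t]$ cannot increase the norm, and (a) follows. For (b), the linear term conditions to $S_t^{M_sv}$. Hence $S_t^{v-M_sv}=\E[R\,|\,[x+W_t]]$, and this has squared norm at most $(s/t)^2\,\E R^2$.
\end{proof}

Next, consider the invariant map $\Phi_t(x):=\sqrt{p_t(x,\cdot)}$ into the unit sphere of $L^2(\nu)$.

\begin{lemma}\label{lem.smooth}
For unit vectors $v,w$, we have
\[
\|\partial_v\Phi_t\|^2=\frac{\ip{v}{M_tv}}{4t},\qquad \|\partial_v\partial_w\Phi_t\|\le\frac2t,\qquad \|M_t(x)-M_t(y)\|\le\frac{8|x-y|}{\sqrt t}.
\]
\end{lemma}

\begin{proof}
We compute
\[
\partial_v\Phi_t=\tfrac12S_t^v\,\Phi_t,\qquad \partial_v\partial_w\Phi_t=\Big(\frac{\partial_v\partial_wp_t}{2p_t}-\frac{S_t^vS_t^w}{4}\Big)\Phi_t.
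\]
As in~\eqref{eq.score}, $\partial_v\partial_wp_t/p_t$ is a conditional expectation of $(\ip{v}{W_t}\ip{w}{W_t}-t\ip vw)/t^2$. By Jensen's inequality, it has $L^2$ norm at most $\sqrt2/t$, while $S_t^vS_t^w$ has $L^2$ norm at most $\sqrt3/t$. This proves the first two claims. The third follows from $\ip{v}{M_tw}=4t\ip{\partial_v\Phi_t}{\partial_w\Phi_t}$.
\end{proof}

The parameter $k$ enters only through the next lemma. Put $t_j:=2^{-j}$, and define invariant functions
\[
a_0:=1,\qquad a_j(x):=\|M_{t_j}(x)-M_{t_{j-1}}(x)\|\in[0,1]\quad(j\ge1).
\]

\begin{lemma}\label{lem.budget}
For every $x$ and $t$, we have $m_t(x)\le2kt$ and $\sum_ja_j(x)^2\lesssim k$.
\end{lemma}

\begin{proof}
First, $m_t\le\E|W_t|^2=dt$. By Lemma~\ref{lem.threshold}(a), we also have
\[
\sum_{j\ge1}a_j^2\le\sum_{j\ge1}\operatorname{tr}(M_{t_j}-M_{t_{j-1}})\le d.
\]
Now suppose that $G$ is finite. By Proposition~\ref{prop.cited}(c), $m_t$ is nondecreasing in $t$ and
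\begin{equation}\label{eq.immse}
\int_0^\infty\frac{m_s}{s^2}\,ds\le2\ln|G|.
\end{equation}
Hence $m_t/t\le\int_t^\infty m_ss^{-2}\,ds\le2\ln|G|$. For a unit vector $v$, differentiation in $z$ gives
\[
t\nabla S_t=\hat u_t+\tfrac1t\Cov^{t,z}\big(X,\ip{u}{z-X}\big),\qquad \nabla\hat u_t=\tfrac1t\Cov^{t,z}(X,u).
\]
Using~\eqref{eq.ibp} and Cauchy--Schwarz, we obtain
\[
\big|\ip{v}{M_tv}-\E|\hat u_t|^2\big|\le\sqrt{m_t/t},\qquad \E\|\nabla\hat u_t\|_\HS^2\le m_t/t^2.
\]
For $j\ge1$, put $\mu_j:=m_{2t_j}/t_j$. These estimates and~\eqref{eq.isometry} give
\[
a_j\le\min\{1,2\sqrt{\mu_j}+\mu_j\}\le3\sqrt{\mu_j}.
\]
Finally, $\mu_j\le4\int_{2t_j}^{4t_j}m_ss^{-2}\,ds$, so $\sum_j\mu_j\le8\ln|G|$ by~\eqref{eq.immse}.
\end{proof}

We can now divide pairs of orbits into two classes. Fix $\delta:=10^{-4}$ and $\Lambda:=10^{10}$.

\begin{definition}
A \textbf{close pair} consists of points $x$ and $y=x+rv$ with $|v|=1$ and $0<r=d_G([x],[y])\le\Lambda^{-1/2}$. Its \textbf{scale} $T$ is the smallest $t_j$ that is at least $\Lambda r^2$, so $\Lambda r^2\le T\le2\Lambda r^2$. The pair is \textbf{visible} if $\ip{v}{M_T(x)v}\ge\delta$, and \textbf{hidden} otherwise.
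\end{definition}

\subsection{An embedding for visible pairs}\label{sec.visible}

Summing the maps $\sqrt{t_j}\,\Phi_{t_j}$ over all scales would charge a direction once for each scale at which it is visible. We therefore damp the scales at which little changes:
\[
\Theta(x):=\big(\sqrt{t_j}\;a_j(x)^2\,\Phi_{t_j}(x)\big)_{j\ge0}\in\bigoplus_{j\ge0}L^2(\nu).
\]

\begin{proposition}\label{prop.visible}
The map $\Theta$ is invariant and $O(\sqrt k)$-Lipschitz, and every visible pair satisfies $\|\Theta(x)-\Theta(y)\|\gtrsim r$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem.smooth}, $a_j$ is $16/\sqrt{t_j}$-Lipschitz. Along a unit-speed segment, the $j$th component of $\Theta$ thus has speed at most $33a_j$. The Lipschitz bound follows from Lemma~\ref{lem.budget} and Minkowski's inequality.

Take a visible pair of scale $T=t_J$, evaluate all matrices at $x$, and put $\beta:=\delta^2/100$. We claim that some $j\le J$ satisfies
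\begin{equation}\label{eq.active}
a_j(x)\ge\beta\qquad\text{and}\qquad\ip{v}{M_{t_j}v}\ge\delta/2.
\end{equation}
Let $i\le J$ be the least index that satisfies the second inequality. By monotonicity, that inequality holds for all $j\ge i$. If $i=0$, we are done. Otherwise, suppose that $a_j<\beta$ for all $i\le j\le J$. For these $j$, Lemma~\ref{lem.threshold}(a) gives
\[
M_{t_j}-M_{t_j}^2\preceq2(M_{t_j}-M_{t_{j-1}})\preceq2\beta I,
\]
so $M_{t_j}$ is within $4\beta$ of an orthogonal projection $P_j$. Consecutive projections are within $9\beta<1$ of each other, so they all have the same rank. Since $M_{t_i}\preceq M_{t_J}$, we have $P_i\preceq P_J+8\beta I$. Equality of ranks then gives $\|P_i-P_J\|=\|P_i(I-P_J)\|\le\sqrt{8\beta}$. Therefore
\[
\|M_{t_J}-M_{t_{i-1}}\|\le9\beta+\sqrt{8\beta}<\delta/2.
\]
This contradicts $\ip{v}{M_{t_J}v}\ge\delta$ and $\ip{v}{M_{t_{i-1}}v}<\delta/2$, and the claim follows.

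Take $j$ as in~\eqref{eq.active}. Since $t_j\ge\Lambda r^2$, Lemma~\ref{lem.smooth} and Taylor's theorem give
\[
\sqrt{t_j}\,\|\Phi_{t_j}(x)-\Phi_{t_j}(y)\|\ge r\big(\sqrt{\delta/8}-\Lambda^{-1/2}\big)\gtrsim r.
\]
For unit vectors $\phi,\psi$ and $a,b\ge0$, we have $a\|\phi-\psi\|\le\|a\phi-b\psi\|+|a-b|\le2\|a\phi-b\psi\|$. Apply this with $a=a_j(x)^2\ge\beta^2$ and $b=a_j(y)^2$.
\end{proof}

\subsection{An embedding for hidden pairs}\label{sec.hidden}

The second embedding records the whole reversed path $Y$, after removing a quarter of its drift.

\subsubsection{Construction}

Put $\theta:=1/4$. Let $\W$ be the measure on continuous paths $\omega\colon[0,1]\to V$ under which $\omega_1\sim\nu$ and $\tau\mapsto\omega_{1-\tau}-\omega_1$ is an independent standard Brownian motion. Given $x$ and $\omega$, let $Y=Y^x(\omega)$ be the solution of
\begin{equation}\label{eq.decode}
Y_t=\omega_t+\theta\int_t^1\nabla f_s(Y_s)\,ds\qquad(0<t\le1).
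\end{equation}
Since $\nabla f$ is smooth and has linear growth, this solution exists, is unique, and is smooth in $x$. The restrictions of $Y$ and $\omega$ to $[t,1]$ determine each other, so we use $\F_t$ for the filtration of either. Define
\begin{equation}\label{eq.density}
L_t^x(\omega):=p_1(x,Y_1)^{\theta}\,p_t(x,Y_t)^{1-\theta}\exp\Big(-\frac{\theta(1-\theta)}2\int_t^1|\nabla f_s(Y_s)|^2\,ds\Big).
\end{equation}
The heat equation reads
\begin{equation}\label{eq.heat}
\partial_tf=\tfrac12\operatorname{tr}\nabla^2f+\tfrac12|\nabla f|^2.
\end{equation}
So under $\W$, It\^o's formula gives $d\big(f_t(Y_t)\big)=(\theta-\frac12)|\nabla f|^2d\tau+\ip{\nabla f}{d\omega}$, and hence
\begin{equation}\label{eq.girsanov}
dL^x=(1-\theta)L^x\ip{\nabla f_t(Y_t)}{d\omega},\qquad L_1^x=p_1(x,\omega_1).
\end{equation}
By linear growth and the Bene\v{s} criterion~\cite[Corollary~3.5.16]{KS}, $L^x$ is a martingale. By Girsanov's theorem, $Y$ solves~\eqref{eq.sde} on $[t,1]$ under $L_t^x\W$. In other words, if $Y$ is drawn from $\Pp_x$ and $\omega$ is defined by~\eqref{eq.decode}, then $\omega$ has density $L_t^x$ on $\F_t$.

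Our embedding is
\[
F(x):=\big((t,\omega)\mapsto\sqrt{L_t^x(\omega)}\,\big)\in L^2(dt\otimes\W),\qquad t\in(0,1].
\]
It is invariant, because~\eqref{eq.decode} and~\eqref{eq.density} depend on $x$ only through the functions $p_t(x,\cdot)$.

\subsubsection{Main estimate}

\begin{proposition}\label{prop.hidden}
The map $F$ is $2$-Lipschitz, and every hidden pair satisfies
\[
\|F(x)-F(y)\|\gtrsim r/\sqrt k.
\]
\end{proposition}

The proof rests on the following derivatives, taken with $\omega$ held fixed:
\[
\xi_t:=\partial_vY_t^x,\qquad\Sigma_t:=\partial_v\log L_t^x.
\]

\begin{lemma}\label{lem.energy}
For every $x,v\in V$, the following hold:
\begin{itemize}
\item[(a)] $\E_x\Sigma_t^2$ is nonincreasing in $t$, and $\int_0^1\E_x\Sigma_t^2\,dt\le6|v|^2$;
\item[(b)] $\E_x|\xi_T|^2\le16\ip{v}{M_T(x)v}$ for every $T\in(0,1]$.
\end{itemize}
\end{lemma}

We prove Lemma~\ref{lem.energy} at the end of this subsection.

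\begin{proof}[Proof of Proposition~\ref{prop.hidden}]
Since $\partial_v\sqrt{L}=\frac12\Sigma\sqrt L$, Lemma~\ref{lem.energy}(a) and Minkowski's inequality along a segment show that $F$ is $\frac{\sqrt6}2$-Lipschitz.

Now take a hidden pair of scale $T$. Put
\begin{gather*}
D_t:=Y_t^x-Y_t^y,\qquad \Delta_t:=\nabla\log p_t(x,Y_t^x)-\nabla\log p_t(y,Y_t^y),\\
\eta_t:=\int\big(\sqrt{L_t^x}-\sqrt{L_t^y}\big)^2d\W,\qquad \mathcal E:=\|F(x)-F(y)\|^2=\int_0^1\eta_t\,dt.
\end{gather*}
By~\eqref{eq.decode}, $D_t=\theta\int_t^1\Delta_s\,ds$.

\medskip\noindent\emph{Step 1: $D_T$ is small.}
Put $x_\varepsilon:=x+\varepsilon v$ for $0\le\varepsilon\le r$, and consider the $\F_T$-measurable event
\[
\mathcal A:=\Big\{\min_\varepsilon L_T^{x_\varepsilon}\ge\tfrac12L_T^x\Big\}.
\]
Off $\mathcal A$, we have $L_T^x\le2\int_0^r|\partial_\varepsilon L_T^{x_\varepsilon}|\,d\varepsilon$. Lemma~\ref{lem.energy}(a) gives $\E_{x_\varepsilon}\Sigma_T^2\le6/T$, and so
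\begin{equation}\label{eq.A}
\int_{\mathcal A^c}L_T^x\,d\W\le2r\sqrt{6/T}\le\tfrac14.
\end{equation}
By Lemma~\ref{lem.smooth}, $\ip{v}{M_T(x_\varepsilon)v}\le\delta+8\Lambda^{-1/2}\le2\delta$. Since $D_T=-\int_0^r\partial_\varepsilon Y_T^{x_\varepsilon}\,d\varepsilon$, Cauchy--Schwarz and Lemma~\ref{lem.energy}(b) give
\begin{equation}\label{eq.DT}
\int_{\mathcal A}|D_T|^2L_T^x\,d\W\le2r\int_0^r\E_{x_\varepsilon}|\xi_T|^2\,d\varepsilon\le64\delta r^2.
\end{equation}

\medskip\noindent\emph{Step 2: $\mathcal E$ controls $\Delta$.}
Put $Z_t:=\sqrt{L_t^xL_t^y}$, so that $\eta_t=2-2\int Z_t\,d\W$. By~\eqref{eq.girsanov} and It\^o's formula,
\[
Z_t+\frac{(1-\theta)^2}8\int_t^1Z_s|\Delta_s|^2\,ds
\]
is a nonnegative local martingale in the time $\tau$. Hence this process and $Z$ are both supermartingales. It follows that $\eta_t$ is nonincreasing in $t$, and that $\int_t^1\int Z_s|\Delta_s|^2\,d\W\,ds\le8\eta_t$. Integrating over $t$ gives
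\begin{equation}\label{eq.hellinger}
\int_0^1t\int Z_t|\Delta_t|^2\,d\W\,dt\le8\mathcal E.
\end{equation}

Put $s_0:=r^2/(100k)$. If $\mathcal E\ge s_0/16$, we are done. Otherwise $\eta_{s_0}\le\mathcal E/s_0\le1/16$, and so
\[
\int\min\{L_{s_0}^x,L_{s_0}^y\}\,d\W\ge1-\sqrt{\eta_{s_0}}\ge\tfrac34.
\]
By~\eqref{eq.A}, the measure $Q:=\mathbf 1_{\mathcal A}\min\{L_{s_0}^x,L_{s_0}^y\}\,\W$ has mass at least $1/2$. We have $Q\le Z_{s_0}\W$, so the supermartingale property and~\eqref{eq.hellinger} yield
\begin{equation}\label{eq.Q}
\int_{s_0}^1t\int|\Delta_t|^2\,dQ\,dt\le8\mathcal E.
\end{equation}
Consequently, some $s\in[s_0,2s_0]$ satisfies $\int|s\Delta_s|^2\,dQ\le8\mathcal E/\ln2\le12\mathcal E$. Cauchy--Schwarz and~\eqref{eq.Q} also give
\[
\int|D_s-D_T|^2\,dQ\le\theta^2\ln(T/s_0)\cdot8\mathcal E=\tfrac12\ln(T/s_0)\,\mathcal E.
\]

\medskip\noindent\emph{Step 3: comparison with $r$.}
Fix $\omega$. Draw $X\in[x]$ from the conditional law for the orbit $[x]$ at $(s,Y_s^x)$. Independently, draw $X'\in[y]$ from the conditional law for $[y]$ at $(s,Y_s^y)$. Call their variances $\mathcal V^x$ and $\mathcal V^y$. Their means differ by $D_s+s\Delta_s$, and $|X-X'|\ge r$ always. Therefore
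\[
r^2\le\mathcal V^x+\mathcal V^y+3|D_T|^2+3|D_s-D_T|^2+3|s\Delta_s|^2.
\]
We integrate this against $Q$. Since $Q\le L_{s_0}^x\W$, Lemma~\ref{lem.budget} gives $\int\mathcal V^x\,dQ\le m_s(x)\le4ks_0$, and likewise for $y$. With~\eqref{eq.DT} and Step~2, we get
\[
\tfrac12r^2\le8ks_0+192\delta r^2+\big(\tfrac32\ln(T/s_0)+36\big)\mathcal E.
\]
The first two terms on the right sum to less than $r^2/10$, and $T/s_0\le200\Lambda k$. Hence $\mathcal E\gtrsim r^2/\ln(2k)\gtrsim r^2/k$.
\end{proof}

\subsubsection{Proof of the energy bounds}

\begin{proof}[Proof of Lemma~\ref{lem.energy}]
We work under $\Pp_x$, and write $\|\cdot\|_2$ for the $L^2(\Pp_x)$ norm. Put $\zeta_t:=\nabla S_t+H_t\xi_t$. Differentiating~\eqref{eq.decode} gives
\begin{equation}\label{eq.xi}
\xi_t=\theta\int_t^1\zeta_s\,ds.
\end{equation}

\medskip\noindent\emph{Step 1: It\^o calculus.}
The generator of~\eqref{eq.sde} is $\mathcal L:=-\partial_t+\frac12\operatorname{tr}\nabla^2+\ip{\nabla f}{\nabla}$. Differentiating~\eqref{eq.heat} once and twice gives
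\[
\mathcal LS=0,\qquad\mathcal L\nabla f=0,\qquad\mathcal L\nabla S=-H\nabla S,\qquad\mathcal LH=-H^2.
\]
By~\eqref{eq.density},
\[
\Sigma_t=\theta S_1+(1-\theta)\big(S_t+\ip{\nabla f_t}{\xi_t}\big)-\theta(1-\theta)\int_t^1\ip{\nabla f_s}{\zeta_s}\,ds.
\]
Since $\xi$ has finite variation, It\^o's formula gives
\begin{equation}\label{eq.mart}
\Sigma_1=S_1,\qquad d\Sigma=(1-\theta)\ip{\zeta}{dB},\qquad dS=\ip{\nabla S}{dB}.
\end{equation}
In particular, $\E\Sigma_t^2$ is nonincreasing in $t$. The processes $S^2$, $\ip{\nabla S}{\xi}$ and $\ip{\xi}{H\xi}$ have respective drifts
\[
|\nabla S|^2,\qquad-\ip{\nabla S}{H\xi}+\theta\ip{\nabla S}{\zeta},\qquad-|H\xi|^2+2\theta\ip{H\xi}{\zeta}.
\]
Using $\xi_1=0$, we conclude that
\begin{align*}
J_t&:=\E\big[S_t^2-2\ip{\nabla S_t}{\xi_t}-\ip{\xi_t}{H_t\xi_t}\big]=\E S_1^2+(1-2\theta)\int_t^1\|\zeta_s\|_2^2\,ds,\\
K_t&:=\E\big[S_t^2-\ip{\nabla S_t}{\xi_t}\big]=\E S_1^2+(1-\theta)\int_t^1\E\ip{\nabla S_s}{\zeta_s}\,ds.
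\end{align*}
Comparing with~\eqref{eq.mart}, and recalling that $\theta=1/4$, we find
\begin{equation}\label{eq.JK}
\E\Sigma_t^2\le\tfrac98J_t,\qquad K_t=\E[S_t\Sigma_t].
\end{equation}

\medskip\noindent\emph{Step 2: two energy identities.}
Put $N_t:=\nabla S_t+H_t\hat u_t$. The definitions and~\eqref{eq.ibp} give
\[
\E\ip{\xi_t}{\zeta_t}=K_t-J_t,\qquad \E\ip{u}{\zeta_t}=\E\ip{\hat u_t}{\zeta_t}=K_t+\E\ip{N_t}{\xi_t}.
\]
Put $I_T:=\int_T^1J_t\,dt$, which is finite for $T>0$. Differentiate $|\xi_t|^2$ and $|u-\xi_t|^2$ by~\eqref{eq.xi} and integrate from $T$ to $1$. The result is
\begin{align}
2\|\xi_T\|_2^2+I_T&=\int_T^1K_t\,dt,\label{eq.energy1}\\
2\|u-\xi_T\|_2^2+I_T&=2|v|^2-\int_T^1\E\ip{N_t}{\xi_t}\,dt.\label{eq.energy2}
\end{align}

\medskip\noindent\emph{Step 3: the error term in~\eqref{eq.energy2}.}
Write $p=p_t(x,\cdot)$. Since $pS_t=-\operatorname{div}(p\,\hat u_t)$, we have $S_t=-\operatorname{div}\hat u_t-\ip{\hat u_t}{\nabla f_t}$. Differentiating shows that $N_t$ is a divergence:
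\[
(N_t)_i=-\frac1p\sum_j\frac{\partial}{\partial z_j}\big(p\,(A_t)_{ij}\big),\qquad\text{where}\quad(A_t)_{ij}:=\frac{\partial(\hat u_t)_j}{\partial z_i}.
\]
For $t<s$, integrating by parts against the density~\eqref{eq.kernel} gives
\[
\E[N_t\,|\,\F_s]=\frac{\E\big[A_t(Y_t)\,(Y_s-Y_t)\,\big|\,\F_s\big]}{s-t}.
\]
Put $\alpha_t:=(\E\|A_t\|_\HS^2)^{1/2}$. By~\eqref{eq.transfer} and the independence of Brownian increments,
\[
\E|A_t(Y_t)(Y_s-Y_t)|^2=(s-t)\alpha_t^2.
\]
Since $\zeta_s$ is $\F_s$-measurable, it follows from~\eqref{eq.xi} that
\[
\Big|\int_T^1\E\ip{N_t}{\xi_t}\,dt\Big|\le\theta\int_T^1\|\zeta_s\|_2\int_T^s\frac{\alpha_t}{\sqrt{s-t}}\,dt\,ds=\theta\int_T^1\sqrt{s-T}\,\|\zeta_s\|_2\;b_s\,ds,
\]
where $b_s:=\int_0^1\alpha_{T+\lambda(s-T)}(1-\lambda)^{-1/2}\,d\lambda$. Minkowski's inequality and~\eqref{eq.isometry} give
\[
\|b\|_{L^2(T,1)}\le\|\alpha\|_{L^2(T,1)}\int_0^1\frac{d\lambda}{\sqrt{\lambda(1-\lambda)}}\le\pi|v|.
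\]
The formula for $J_t$ gives $\int_T^1(s-T)\|\zeta_s\|_2^2\,ds\le2I_T$. So~\eqref{eq.energy2} implies
\[
2\|u-\xi_T\|_2^2+I_T\le2|v|^2+\tfrac{\pi\sqrt2}4\,|v|\sqrt{I_T}.
\]
Solving this quadratic inequality, we obtain
\begin{equation}\label{eq.apriori}
I_T\le5|v|^2,\qquad\|\xi_T\|_2\le3|v|.
\end{equation}
Letting $T\to0$ and using~\eqref{eq.JK} proves (a).

\medskip\noindent\emph{Step 4: proof of (b).}
By~\eqref{eq.JK}, $K_t\le\|S_t\|_2\sqrt{9J_t/8}\le J_t+\E S_t^2$. So~\eqref{eq.energy1} gives
\begin{equation}\label{eq.tail}
\|\xi_T\|_2^2\le\int_T^1\ip{v}{M_tv}\,\frac{dt}t.
\end{equation}
The vector $\xi_T$ is linear in $v$, so we may split $v=M_Tv+(I-M_T)v$. By~\eqref{eq.apriori}, the first summand contributes at most $3|M_Tv|\le3\ip{v}{M_Tv}^{1/2}$ to $\|\xi_T\|_2$. By~\eqref{eq.tail} and Lemma~\ref{lem.threshold}(b), the second contributes at most
\[
\Big(\ip{v}{M_Tv}\int_T^\infty\frac{T}{t^2}\,dt\Big)^{1/2}=\ip{v}{M_Tv}^{1/2}.\qedhere
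\]
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Consider the invariant map $(\Theta,\sqrt k\,F)$. By Propositions~\ref{prop.visible} and~\ref{prop.hidden}, it descends to an $O(\sqrt k)$-Lipschitz map on $V/G$. Any two orbits at distance $r\in(0,\Lambda^{-1/2}]$ are represented by a close pair, which is either visible or hidden. In both cases, their images are at distance $\gtrsim r$. Thus every subset of $V/G$ of diameter at most $\Lambda^{-1/2}$ has Euclidean distortion $O(\sqrt k)$.

Conjugating $G$ by a dilation rescales the quotient metric and does not change $k$. Hence the same bound holds for every finite subset of $V/G$, and Proposition~\ref{prop.cited}(a) completes the proof.
\end{proof}

\section{Portfolio of consequences}\label{sec.applications}

In this part, we supply matching lower bounds and specialize Theorem~\ref{thm.main} to several families of quotients.

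\subsection{The contortion of a finite group}

\begin{theorem}\label{thm.contortion}
Let $G$ be a nontrivial finite group.
\begin{itemize}
\item[(a)] We have $\Upsilon(G)\lesssim\sqrt{\log|G|}$. Consequently, $c_2(X/G)\lesssim\sqrt{\log|G|}\cdot c_2(X)$ whenever $G$ acts isometrically on a metric space $X$.
\item[(b)] If $G$ is abelian, then $\Upsilon(G)\asymp\sqrt{\log|G|}$.
\item[(c)] If $|G|\ge16$, then $\Upsilon(G)\gtrsim\sqrt{\log|G|/\log\log|G|}$.
\end{itemize}
\end{theorem}

The lower bounds come from the following lemma, which adapts the quotients of the cube by codes in~\cite{KN} to arbitrary abelian groups. Its proof closes this subsection.

\begin{lemma}\label{lem.abelian}
Let $A$ be a nontrivial finite abelian group, and put $n:=\lceil16\ln|A|\rceil$. Then some subgroup $B\le A$ has a unitary action on $\mathbb C^n$ with $c_2(\mathbb C^n/B)\gtrsim\sqrt n$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm.contortion}]
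Part (a) follows from Theorem~\ref{thm.main} and Proposition~\ref{prop.cited}(b).

Contortion cannot increase on passing to a quotient group, since representations of the quotient are representations of $G$. It also cannot increase on passing to a subgroup $K\le G$, by the local-to-global argument of~\cite[Section~2.4]{BDMQV}. Indeed, a representation $U$ of $K$ sits inside the induced representation $U'$ of $G$. In $\R^{G/K}\oplus U'$, every element outside $K$ moves the basis vector $e_K$ by $\sqrt2$. So $x\mapsto(e_K,x)$ embeds a neighborhood of the origin in $U/K$ isometrically into the quotient by $G$. Now rescale and apply Proposition~\ref{prop.cited}(a).

Lemma~\ref{lem.abelian} therefore gives (b). For (c), take the subgroup $K$ provided by Proposition~\ref{prop.cited}(d). Both $[K,K]$ and $K/[K,K]$ are abelian, and one of them has order at least $\sqrt{|K|}$. Apply (b) to that group.
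\end{proof}

\begin{corollary}\label{cor.sharp}
For all $d\ge1$ and $N\ge2$,
\[
\sup\big\{c_2(\R^d/G):G\le\Orth(d),\ |G|\le N\big\}\asymp\sqrt{\min\{d,\log N\}}.
\]
\end{corollary}

\begin{proof}
The upper bound is Theorem~\ref{thm.main}. For the lower bound, put $m:=\lfloor\min\{d,\log_2N\}/24\rfloor$. If $m=0$, use $c_2\ge1$. Otherwise, apply Lemma~\ref{lem.abelian} to $A=C_2^m$. Here $2n\le24m\le d$, and we let the group act trivially on the remaining coordinates.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem.abelian}]
Write $A$ additively and put $\ell:=\ln|A|$, so that $16\ell\le n\le18\ell$. Let $q$ be the least positive integer with $\ln|qA|<\ell/q$. It exists because the exponent of $A$ qualifies, and $q\ge2$. Put $B:=\{a\in A:qa=0\}$. For every proper divisor $h$ of $q$, we have $|hB|=|hA|/|qA|$, and so
\[
\ln|hB|\ge\frac\ell h-\frac\ell q\ge\frac{n}{36h}.
\]

Draw characters $\chi_1,\ldots,\chi_n$ of $B$ independently and uniformly. Call a nonzero $w\in\mathbb Z^n\cap[-q/2,q/2]^n$ a \emph{relation} if $\prod_i\chi_i^{w_i}=1$. For a fixed such vector $w$, the number $h:=\gcd(w_1,\ldots,w_n,q)$ is a proper divisor of $q$, and $w$ is a relation with probability $1/|hB|\le e^{-n/(36h)}$.

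Let $\varepsilon>0$ be a small universal constant, and put $\lambda:=\varepsilon/h^2$. The number of $w\in h\mathbb Z^n$ with $|w|^2\le\varepsilon n$ is at most
\[
\lambda^{-\lambda n}\Big(\sum_{m\in\mathbb Z}\lambda^{m^2}\Big)^n\le e^{\lambda n(3+\ln(1/\lambda))}\le e^{n/(72h)}.
\]
A nonzero such $w$ requires $h\le\sqrt{\varepsilon n}$. So a relation with $|w|^2\le\varepsilon n$ exists with probability at most
\[
\sqrt{\varepsilon n}\;e^{-\sqrt n/(72\sqrt\varepsilon)}\le72\varepsilon<1.
\]
Fix characters with no such relation, and let $B$ act on $\mathbb C^n$ by $\operatorname{diag}(\chi_1,\ldots,\chi_n)$.

Let $\varphi$ be an invariant map into a Hilbert space, with lower and upper Lipschitz bounds $1$ and $D$ on the quotient. Let $z,z'$ be independent and uniform on the group of vectors whose entries are $q$th roots of unity. Obtain $z^{(j)}$ from $z$ by multiplying its $j$th entry by $e^{2\pi i/q}$. By invariance, the Fourier transform of $\varphi$ on this group is supported on $0$ and the relations. Since $|\sin(\pi w_j/q)|\ge2|w_j|/q$, Parseval's identity gives
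\[
\frac{4\pi^2nD^2}{q^2}\ge\sum_j\E\|\varphi(z^{(j)})-\varphi(z)\|^2\ge\frac{16\varepsilon n}{q^2}\sum_{w\ne0}\|\hat\varphi(w)\|^2=\frac{8\varepsilon n}{q^2}\,\E\|\varphi(z)-\varphi(z')\|^2.
\]
By Hoeffding's inequality, $\max_{b\in B}\operatorname{Re}\ip{z}{bz'}\le n/2$ with probability at least $1-|B|e^{-n/8}\ge1/2$. On this event, $d_B([z],[z'])^2\ge n$. The last expectation is therefore at least $n/2$, and $D^2\ge\varepsilon n/\pi^2$.
\end{proof}

\subsection{Flat tori and orbifolds}

A complete connected flat orbifold is a quotient of $\R^d$ by a discrete group of isometries. Theorem~\ref{thm.main} thus gives the following.

\begin{corollary}
Every complete connected flat orbifold of dimension $d$ has Euclidean distortion $O(\sqrt d)$. In particular, $c_2(\R^d/L)\lesssim\sqrt d$ for every lattice $L$.
\end{corollary}

For tori, this matches the lower bound of Khot and Naor~\cite{KN}. For orbifolds, it confirms the polynomial growth suggested in~\cite{EB} for embeddings into Hilbert space. The same bound holds for $S^d/G$ with $G\le\Orth(d+1)$ closed, because the spherical and chordal metrics differ by a factor of at most $\pi/2$.

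\subsection{Point clouds, graphs and databases}

The next three families are shown in~\cite[Section~3.6]{BDMQV} to have unbounded distortion as $n\to\infty$, for $m\ge3$. Theorem~\ref{thm.main} and the bound $\log n!\le n\log n$ limit how fast it can grow.

\begin{corollary}
For $m,n\ge2$, point clouds, weighted graphs and unlabeled databases satisfy
\begin{align*}
c_2\big((\R^m)^n/S_n\big)&\lesssim\sqrt{n\min\{m,\log n\}},\\
c_2\big(\R^{\binom n2}/S_n\big)&\lesssim\sqrt{n\log n},\\
c_2\big(\R^{m\times n}/(S_m\times S_n)\big)&\lesssim\sqrt{m\log m+n\log n}.
\end{align*}
\end{corollary}

\section{Discussion}

\subsection{Why part of the drift is removed}

The trivial group already shows the role of $\theta$. There, $\xi_t=(1-t^\theta)v$ and $J_t=t^{2\theta-1}|v|^2$. With $\theta=0$, the integral of $J_t$ diverges, since the direction $v$ is paid for at every scale. With $0<\theta<1/2$, the path $Y$ gradually absorbs the displacement $v$, and the observed path $\omega$ stops paying for it. Lemma~\ref{lem.energy} shows that this mechanism works for every group, with constants that do not depend on the dimension.

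\subsection{Open problems}

Theorem~\ref{thm.contortion} leaves a factor $\sqrt{\log\log|G|}$ for individual nonabelian groups. For example, it gives $\sqrt n\lesssim\Upsilon(S_n)\lesssim\sqrt{n\log n}$. Which end is correct?

Our target space is infinite-dimensional, unlike those of~\cite{MQ,DWTFB,EB}. What is the least dimension in which distortion $O(\sqrt k)$ can be achieved? Finally, our universal constant is large, so the exact values requested in~\cite{BDMQV} for small groups remain open.

\appendix

\section{Results from the literature}

Apart from standard stochastic calculus~\cite{KS}, our proofs use the following.

\begin{proposition}\label{prop.cited}
\leavevmode
\begin{itemize}
\item[(a)] \emph{(\cite[Proposition~31]{CIM})} The Euclidean distortion of a metric space is the supremum of the Euclidean distortions of its finite subsets.
\item[(b)] \emph{(\cite[Theorem~7]{BDMQV})} If a finite group $G$ acts isometrically on a metric space $X$, then $c_2(X/G)\le\Upsilon(G)\,c_2(X)$.
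\item[(c)] \emph{(\cite{GSV})} Let $X$ be a random vector with at most $N$ values, independent of a standard Brownian motion $W$. Then $m_t:=\E|X-\E[X|X+W_t]|^2$ is nondecreasing, and $\frac12\int_0^\infty m_tt^{-2}\,dt$ equals the entropy of $X$, which is at most $\ln N$.
\item[(d)] \emph{(\cite[Theorem~1]{Sabatini})} Every finite group $G$ with $|G|\ge3$ has a nilpotent subgroup of class at most $2$ and order at least $|G|^{1/(32\log\log|G|)}$.
\end{itemize}
\end{proposition}

\section{Regularity for closed groups}\label{app.regularity}

Parts (a) and (b) of the next lemma are classical, with (a) a version of Bieberbach's theorem. We include proofs for convenience.

\begin{lemma}\label{lem.regularity}
Let $G\le\Euc(d)$ be closed.
\begin{itemize}
\item[(a)] The group $G$ preserves an affine subspace $U$ on which it acts cocompactly.
\item[(b)] Haar measure on $G$ is bi-invariant, and the measure of $\{g:|go-o|\le r\}$ grows at most polynomially in $r$ for each point $o$.
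\item[(c)] Let $x$ and $t>0$ range over compact sets, and put $\ell(z):=1+\operatorname{dist}(z,U)$. Then $p_t$ is smooth, positive and bounded, and $|\nabla f_t|+\|H_t\|\le C\ell$. All derivatives of $f_t$ and $\hat u_t$ in $(t,x,z)$ are bounded by polynomials in $\ell$. The constants may depend on $G$ and on the compact sets.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), take an invariant affine subspace $U$ of least dimension, and an orbit $O\subseteq U$. Suppose that the action on $U$ is not cocompact. Then $U\setminus O$ contains arbitrarily large open balls, which we may move by $G$ so that they touch $O$ at one fixed point. In the limit, $O$ misses an open half-space. So the closed convex hull $K$ of $O$ is a proper subset of $U$.

Let $U_0$ be the lineality space of $K$. The group acts on $U/U_0$ and preserves the line-free closed convex set $K/U_0$. Choose a linear functional that is positive on the nonzero elements of its recession cone, and average it over the compact closure of the linear parts of $G$. The averaged functional attains its minimum over $K/U_0$ on a compact invariant set. The circumcenter of that set is a fixed point, whose preimage is a proper invariant affine subspace of $U$. This is a contradiction.

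For (b), put $G_r:=\{g:|go-o|\le r\}$. By a packing argument, $(1+2r)^d$ left translates of the compact identity neighborhood $G_1$ cover $G_r$. This gives polynomial growth of left Haar measure. Since $G_1h^j\subseteq G_{1+|j||ho-o|}$ for all $j\in\mathbb Z$, the modular function must equal $1$ at every $h$.

For (c), smoothness and boundedness of $p_t$ follow from (b) and invariance. Place the origin in $U$, and write $z=z'+z''$ with $z'\in U$ and $z''\in U^\perp$. By invariance and (a), we may assume that $z'$ lies in a fixed compact set. The law behind $\E^{t,z}$ has density proportional to
\[
\exp\big(-|z'-gx'|^2/(2t)+\ip{z''}{\bar gx''}/t\big).
\]
The second term in the exponent is $O(\ell)$, uniformly in $g$. So (b) gives
\[
\E^{t,z}\exp\big(|z'-gx'|^2/(4t)\big)\le e^{C\ell},
\]
and hence $\E^{t,z}|z'-gx'|^{2n}\le C_n\ell^n$ for every $n$. Since $\bar gx''$ is bounded, both $\nabla f_t=(\hat x_t-z)/t$ and $H_t=\Cov^{t,z}(X)/t^2-I/t$ are $O(\ell)$. All other derivatives are polynomials in $1/t$ and the conditional moments of $z-X$ and $\bar g$.
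\end{proof}

The function $\ell$ is invariant, so~\eqref{eq.transfer} shows that $\ell^*:=\sup_t\ell(Y_t)$ has Gaussian tails under $\Pp_x$. On any interval $[T,1]$ with $T>0$, equation~\eqref{eq.xi} and Gr\"onwall's inequality give $|\xi_t|\le Ce^{C\ell^*}$. Thus all integrands in the proof of Lemma~\ref{lem.energy} have finite moments of every order on $[T,1]$, and the stochastic integrals there are true martingales.

\end{document}
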